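\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\dil}{\operatorname{dil}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonlinear corners in nilpotent groups]{Polylogarithmic bounds for nonlinear corners in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove polylogarithmic density bounds in Leibman's nilpotent polynomial Szemer\'edi theorem for the configurations $x,\,xa^{P(n)},\,xb^{Q(n)}$. The group may have any nilpotency class, and $P,Q$ may be any jointly intersective polynomials of distinct positive degrees. The bounds follow from an effective recurrence theorem, in which the measure of the triple intersection is almost optimal. The proof combines a single-scale inverse theorem that is uniform in the modulus, a slicing of the group transversally to its centre, and an entropy increment argument.
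\end{abstract}

\maketitle

\section{Introduction}

A long-standing aim in additive combinatorics is to attach reasonable bounds to the density theorems first discovered through ergodic theory. Bergelson and Leibman \cite{BL} proved that dense subsets of $\Z^k$ contain every polynomial configuration with vanishing constant terms, and Leibman \cite{Le} extended this to finitely generated nilpotent groups. Neither proof gives a bound. Gowers \cite{Go} raised the problem of finding one in the commutative case; see also \cite[Problem 3.3]{PeS}. Peluse and Prendiville \cite{PP1,PP2} showed that a subset of $\{1,\dots,R\}$ without $x,x+n,x+n^2$ has density $O((\log R)^{-c})$. Peluse \cite{Pe} obtained bounds for all progressions with distinct degrees and vanishing constant terms, and Shao and Wang \cite{SW} made them polylogarithmic. In two dimensions, Peluse, Prendiville and Shao \cite{PPS} proved a polylogarithmic bound for
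\[
(x,y),\quad (x+n,y),\quad (x,y+n^2),
\]
and Kravitz, Kuca and Leng \cite{KKL1} treated corners with polynomial side length. In all these works the directions commute. When they do not, we know of no bound for a nonlinear configuration with three points, even for the simplest one,
\begin{equation}\label{heis}
(x,y,z),\quad (x+n,y,z),\quad (x,y+n^2,z+xn^2),
\end{equation}
which lives on the Heisenberg group. In this article we obtain polylogarithmic bounds for \eqref{heis} and for its analogues in nilpotent groups of every class. We first fix some terminology.

\medskip
\noindent\textit{Nilpotent bilinear averages.}
Throughout, $P,Q\in\Z[n]$ have distinct positive degrees $d_1,d_2$. They are \emph{jointly intersective} if they have a common root modulo every positive integer; this holds, for example, if $P(0)=Q(0)=0$. A \emph{nilpotent pair of class $s$} consists of invertible measure-preserving transformations $T,S$ of a probability space $(\Omega,\mu)$ which generate a nilpotent group of class at most $s$. For an arithmetic progression $I\subset[1,N]$ with common difference $q$, we put
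\[
\mathfrak A_I(f,g)=\frac qN\sum_{n\in I}T^{P(n)}f\cdot S^{Q(n)}g,\qquad Tf=f\circ T .
\]
Our first result is an inverse theorem for these single-scale averages.

\begin{theorem}\label{inverse}
The following holds for every integer $C$ that is sufficiently big in terms of $P,Q,s$. Let $0<\delta\le 1/2$, let $q\ge1$ be divisible by every positive integer up to $\delta^{-C}$, and let $N\ge q^C$. Let $I\subset[1,N]$ be a progression with common difference $q$, and let $(T,S)$ be a nilpotent pair of class $s$. If $|f|,|g|\le1$ and $\|\mathfrak A_I(f,g)\|_{L^1(\mu)}\ge\delta$, then
\[
\Big\|\frac1M\sum_{m=1}^M T^{q^Cm}f\Big\|_{L^1(\mu)}\ge\delta^C\qquad\text{for all integers } 1\le M\le \delta^Cq^{-C}N^{d_1}.
\]
The same conclusion holds with $(S,g,d_2)$ in place of $(T,f,d_1)$.
\end{theorem}

Inverse theorems of this type go back to \cite{PP1,Pe} for one transformation. For commuting transformations they are due to \cite{PPS} and to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, who allow any number of polynomials of distinct degrees. For us it is important that the lower bound $\delta^C$ does not deteriorate as $q$ grows. We now state the recurrence theorem.

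\begin{theorem}\label{recurrence}
Let $P,Q$ be jointly intersective, $s\ge1$ and $0<\eta<1$. There is $C=C(P,Q,s,\eta)$ such that, for every nilpotent pair $(T,S)$ of class $s$ and every set $A$ of measure $\alpha>0$, some integer
\[
1\le n\le\exp\big((2/\alpha)^C\big)
\]
satisfies $P(n)Q(n)\ne0$ and
\[
\mu\big(A\cap T^{-P(n)}A\cap S^{-Q(n)}A\big)\ge(1-\eta)\alpha^3 .
\]
\end{theorem}

Let us compare this with the qualitative theory. Large intersections for commuting transformations were obtained by Chu, Frantzikinakis and Host \cite{CFH} for monomials of distinct degrees, and by Frantzikinakis and Kuca \cite{FK} for linearly independent polynomials. Jointly intersective families were introduced by Bergelson, Leibman and Lesigne \cite{BLL}; see Frantzikinakis and Sclosa \cite{FS} for commuting transformations. The closest earlier work is that of Koutsogiannis, Kuca and Sun \cite{KKS}, who recently proved large intersection results for a class of distinct-degree families in nilpotent systems of class two. These results give no bound on $n$. Theorem~\ref{recurrence} gives one, and it has no restriction on the class. Standard examples show that several features of our statements cannot be improved.

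\begin{prop}\label{sharp}
In Theorem~\ref{recurrence}, joint intersectivity is necessary, $1-\eta$ cannot be replaced by a number greater than $1$, and nilpotency cannot be omitted. In Theorem~\ref{inverse}, the hypothesis $d_1\neq d_2$ cannot be weakened to linear independence of $P$ and $Q$.
\end{prop}

Our last main result is the density bound. We write $B_R$ for the ball of radius $R$ about the identity in a word metric.

\begin{theorem}\label{density}
Let $P,Q$ be jointly intersective and $s\ge1$. There is $c=c(P,Q,s)>0$ with the following property. Let $a,b$ be elements of a finitely generated nilpotent group of class at most $s$, and let $R\ge2$. If $E\subset B_R$ contains no configuration
\[
x,\quad xa^{P(n)},\quad xb^{Q(n)}\qquad(n\ge1,\ P(n)Q(n)\ne0),
\]
then $\#E\le K\,\#B_R\,(\log R)^{-c}$, where $K$ does not depend on $E$ or $R$.
\end{theorem}

In particular, a subset of $\{1,\dots,R\}^2\times\{1,\dots,R^2\}$ that avoids \eqref{heis} for all $n\ge1$ has $O(R^4(\log R)^{-c})$ elements.

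\begin{remark}
We treat only configurations with three points and distinct degrees. Longer configurations and equal degrees are not covered, and we do not claim that the polylogarithmic bound is optimal.
\end{remark}

\medskip
\noindent\textit{Key ideas in proofs.} We grade the free nilpotent group by giving $a$ and $b$ the weights $d_1$ and $d_2$, and we remove its layers one at a time, starting from the top.
\begin{itemize}
\item In Section~\ref{sec:central} we control the counting operator by differences along the top layer, which is central. The tool is the PET induction of Bergelson \cite{Be}, in the nilpotent form of Leibman \cite{Le} and Walsh \cite{Wa}. Before lowering any degree, we iterate Cauchy--Schwarz until the resulting words reach the whole top layer. This is a multilinear version of the iterated $T^*T$ method of Christ \cite{Ch} and Ricci--Stein \cite{RS}. As in \cite{Pe,KKL2}, the correct scale comes from equidistribution of multilinear forms.

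\item In Section~\ref{sec:single} we remove the central differences. We use the degree lowering method of Peluse and Prendiville \cite{PP1,Pe}, alternating between two functions as in \cite{FK}. The step particular to our setting is Lemma~\ref{slicing}: if one function is invariant under the top layer, then the group can be cut into $b$-invariant slices, each of which carries the same problem for the quotient group.

\item In Section~\ref{sec:rec} we pigeonhole over scales, following Bourgain \cite{Bo}. We measure progress by entropy, as Fox \cite{Fo} did for the removal lemma. Only $O(\log(2/\alpha))$ scales are then needed, so we can afford to raise the modulus to a fixed power at each of them.
\end{itemize}

\subsection*{Notation} We write $e(\theta)=e^{2\pi i\theta}$, and $\cC$ denotes complex conjugation. Implied constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $P,Q,s$. A function is called \emph{bounded} if it is $O(1)$. For $\omega\in\{0,1\}^t$ and $h=(h_1,\dots,h_t)$, we put $|\omega|=\sum\omega_i$, $\omega\cdot h=\sum\omega_ih_i$ and $\Sigma h=\sum h_i$. For two tuples $h^0,h^1$ we put $h^\omega=(h_1^{\omega_1},\dots,h_t^{\omega_t})$. By symmetry we assume from now on that $d_1<d_2$. The leading coefficients of $P$ and $Q$ are $c_P$ and $c_Q$.

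\section{Preliminaries}\label{sec:prelim}

This section sets up the groups and conventions used in Sections~\ref{sec:central} and \ref{sec:single}, and contains three elementary lemmas.

\medskip
\noindent\textit{Graded quotients.}
Grade the free nilpotent real Lie algebra of class $s$ on generators $X,Y$ by giving them the weights $d_1,d_2$. For $d_1\le W\le sd_2$, let $\g=\bigoplus_{w\le W}\g_w$ be its quotient by the components of weight greater than $W$. We regard $\g$ as a group under the Baker--Campbell--Hausdorff product. The component of $x$ in $\g_w$ is $x_w$, and $\dil_\lambda x=\sum\lambda^wx_w$. Let $\Gamma=\Gamma_W$ be the subgroup generated by $a=X$ and $b=Y$. We use the following facts from Malcev's theory; see \cite[Chapter 5]{CG} and \cite[Chapter 6]{Se}.

\begin{itemize}
\item[(G1)] The group $\Gamma$ lies between two rational additive lattices of $\g$. The central subgroup $Z=\Gamma\cap\g_W$ is a lattice in $\g_W$, and $\Gamma_W/Z=\Gamma_{W-1}$ for $W>d_1$. The group $\Gamma_{sd_2}$ is the free nilpotent group of class $s$ on $a,b$.
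\item[(G2)] A group of rational points of $\g$ whose image spans $\g/[\g,\g]$ contains a positive power of every rational point.
\end{itemize}

Note that $\Gamma_{d_1}=\Z$ and $\Gamma_{d_2}=\Z^2$. Put $l=\dim\g_W$ and $D=\sum w\dim\g_w$. The boxes $B(R)=\{x\in\Gamma:|x_w|\le R^w\text{ for all }w\}$ have $\asymp R^D$ elements for $R\ge1$, and $B(R)B(R)\subset B(O(R))$. For $z\in Z$ we have $xz=x+z$. For $h\in Z^t$ we write
\[
\Delta_hf(x)=\prod_{\omega\in\{0,1\}^t}\cC^{|\omega|}f(x+\omega\cdot h).
\]

\medskip
\noindent\textit{Conventions.}
We fix $0<\delta\le1/2$, a positive integer $q$ divisible by every positive integer up to $\delta^{-C_0}$, and $N\ge q^{C_0}$. A quantity is \emph{large} if its absolute value is at least $\delta^{O(1)}$. A \emph{modulus} is a power $q^k$ with $1\le k\lesssim1$. In each statement, the exponents and constants in the conclusion depend only on those in the hypothesis and on $P,Q,s$, and $C_0$ is taken big in terms of all of them. In particular, any modulus may play the role of $q$.

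A function on $\Gamma$ is \emph{admissible} if it is bounded and supported in $B(O(N))$. A \emph{progression of step $r$} is the intersection of a residue class modulo $r$ with an interval contained in $[-O(N),O(N)]$; its step is always a modulus. For such a progression $I$, and for any modulus $r$, we normalize sums by
\[
\int f=N^{-D}\sum_{x\in\Gamma}f(x),\qquad
\E_{n\in I}=\frac rN\sum_{n\in I},\qquad
\E_{h\in(rZ)^t}=\Big(\frac r{N^W}\Big)^{lt}\sum_{h\in(rZ)^t}.
\]
In the last sum only $|h|\lesssim N^W$ will ever contribute. Thus all three operations have total mass $O(1)$ on the relevant ranges, and H\"older's inequality and the pigeonhole principle apply up to constants. A set is \emph{large} if its normalized counting measure is large. The counting operator is
\[
\Lambda_I(f_0,f_1,f_2)=\E_{n\in I}\int f_0(x)f_1(xa^{P(n)})f_2(xb^{Q(n)}).
\]
Here $f_0$ is always admissible, so bounded functions $f_1,f_2$ may be truncated to admissible ones without changing $\Lambda_I$. If $r'$ is a multiple of the step of $I$, then $\Lambda_I$ is the mean of the $\Lambda_{I'}$ over the classes $I'\subset I$ modulo $r'$.

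\medskip
\noindent\textit{Smooth functions and major arcs.}
Let $c\in\{a,b\}$ have weight $d$. Given a modulus $r$ and a large $\epsilon\le1$, we call $u$ \emph{$c$-smooth} if
\[
|u(x)|\le1,\qquad |u(xc^r)-u(x)|\le \frac{r}{\epsilon N^d}\qquad(x\in\Gamma).
\]
We define
\[
[f]_c=\sup_{u\ c\text{-smooth}}\Big|\int fu\Big|,\qquad
\M_d=r^{-1}\Z+[-\epsilon^{-1}N^{-d},\,\epsilon^{-1}N^{-d}].
\]
Both increase when $r$ is replaced by a multiple or $\epsilon$ is decreased. We therefore suppress $r$ and $\epsilon$: an assertion about these objects is made for suitable $r$ and $\epsilon$, chosen uniformly as above. Conjugates, central translates and products of boundedly many $c$-smooth functions are $c$-smooth.

Let $g$ be admissible. Define its spectral measure by $\int g(xc^m)\overline{g(x)}=\int_{\R/\Z} e(m\theta)\,d\nu_g(\theta)$. With the parameters of $\M_d$, put $H=\lfloor\epsilon N^d/(100r)\rfloor$ and $\mathsf Ag(x)=H^{-1}\sum_{m=1}^Hg(xc^{rm})$. The multiplier of $\mathsf A$ is within $1/10$ of $1$ on $\M_d$, and $\mathsf A^*\mathsf Ag$ is a bounded multiple of a $c$-smooth function. Hence
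\begin{equation}\label{spectral}
\nu_g(\M_d)\le2\int|\mathsf Ag|^2\lesssim[g]_c .
\end{equation}

We use Weyl's inequality in the following form \cite[Proposition 4.3]{GT}. If $|\sum_{k=1}^Le(\sum_{i\le d}\alpha_ik^i)|\ge\epsilon L$ with $0<\epsilon\le1/2$, then some $1\le k_0\le\epsilon^{-O_d(1)}$ satisfies $\|k_0\alpha_i\|_{\R/\Z}\le\epsilon^{-O_d(1)}L^{-i}$ for $1\le i\le d$.

\begin{lemma}\label{weyl}
\textup{(a)} If $\E_{n\in I}e(\beta P(n)+\xi Q(n))$ is large, then $\beta\in\M_{d_1}$ and $\xi\in\M_{d_2}$.

\textup{(b)} If $g$ is admissible and $\int|\E_{n\in I}g(xa^{P(n)})|^2$ is large, then $[g]_a$ is large.
\end{lemma}

\begin{proof}
Write $n=n_0+rk$ with $1\le k\le L$, where $L\ge\delta^{O(1)}N/r$. The coefficients of $k^{d_2}$ and $k^{d_1}$ in the phase are $r^{d_2}c_Q\xi$ and $r^{d_1}(c_P\beta+B\xi)$, where $B$ is an integer of size $O(N^{d_2-d_1})$. The integers $k_0,c_P,c_Q$ divide $q$. So Weyl's inequality gives $\xi\in\M_{d_2}$ and $c_P\beta+B\xi\in\M_{d_1}$, and (a) follows. For (b), the integral equals $\int|\E_{n\in I}e(\theta P(n))|^2d\nu_g(\theta)$. By (a), $\nu_g(\M_{d_1})$ is large, and we apply \eqref{spectral}.
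\end{proof}

\begin{lemma}\label{absorb}
If $u$ is $a$-smooth and $\Lambda_I(f_0,uf_1,f_2)$ is large, then $\Lambda_{I'}(f_0',f_1,f_2)$ is large for some progression $I'$ and admissible $f_0'$. The same holds for a $b$-smooth factor of $f_2$.
\end{lemma}

\begin{proof}
Let $r$ be a common multiple of the step of $I$ and the modulus of $u$. Split $I$ into classes modulo $r$, and split each class into $O(\delta^{-C})$ pieces $I'$ of diameter at most $\delta^CN$. If $n,n'\in I'$, then $P(n)-P(n')$ is a multiple of $r$ of size $O(\delta^CN^{d_1})$. Thus $u(xa^{P(n)})=u(xa^{P(n')})+O(\delta^C/\epsilon)$. Fixing one $n'$ in each piece changes $\Lambda_I$ by $O(\delta^C/\epsilon)$, which is negligible for big $C$. Now choose the best piece and put $f_0'(x)=f_0(x)u(xa^{P(n')})$. The second case is identical.
\end{proof}

\medskip
\noindent\textit{Dual functions.}
Suppose that $G$ and $b_1,\dots,b_t$ are functions on a product of $t\ge1$ finite probability spaces, and that $b_i$ is bounded and independent of the $i$th variable. Then $t$ applications of Cauchy--Schwarz give the box inequality
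\begin{equation}\label{box}
\Big|\operatorname*{avg}_hG(h)\prod_ib_i(h)\Big|^{2^t}\lesssim\operatorname*{avg}_{h^0,h^1}\prod_\omega\cC^{|\omega|}G(h^\omega),
\end{equation}
whose right side is nonnegative. The next lemma is the dual--difference interchange of \cite{PP1}.

\begin{lemma}\label{dual}
Let $F=\E_{n\in I}F_n$ with $F_n$ admissible, and let $\chi_h$, $h\in(rZ)^t$, be bounded functions. Let $\mathfrak m$ be an $rZ$-invariant measure on $\Gamma$ with $\mathfrak m(B(O(N)))\lesssim1$. If $\E_{h\in(rZ)^t}\int\Delta_hF\cdot\chi_h\,d\mathfrak m$ is large, then
\[
\E_{n\in I}\int\Delta_{h^1-h^0}F_n(x)\prod_\omega\cC^{t+|\omega|}\chi_{h^\omega}(x-\Sigma h^0)\,d\mathfrak m(x)
\]
is large for a large set of pairs $h^0,h^1\in(rZ)^t$ of size $O(N^W)$.
\end{lemma}

\begin{proof}
There is nothing to prove for $t=0$. For $t\ge1$, restrict each $h_i$ to a ball of radius $O(N^W)$ and conjugate $t$ times. Every factor of $\cC^t\Delta_hF(x)$ other than $F(x+\Sigma h)$ omits some $h_i$. Expand that one factor as an average over $n$. For fixed $x,n$, apply \eqref{box} to $G(h)=F_n(x+\Sigma h)\,\cC^t\chi_h(x)$. Then use H\"older's inequality in $x,n$, and replace $x$ by $x-\Sigma h^0$.
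\end{proof}

\section{Central uniformity estimates}\label{sec:central}

In this section we show that $\Lambda_I$ is controlled by differences along $Z$. We assume throughout that $l\ge1$.

A polynomial map $\gamma$ from $\R^\rho$ to $\g$ is \emph{adapted} if $\gamma(\Z^\rho)\subset\Gamma$ and $\deg\gamma_w\le w$ for all $w$. The adapted maps form a group. All those that occur below depend only on $P,Q,s$, so they send integer points of size $O(N)$ into $B(O(N))$. The \emph{top part} of $\gamma$ is
\[
\gamma^\circ(u)=\lim_{\lambda\to\infty}\dil_{1/\lambda}\gamma(\lambda u).
\]
It has rational coefficients and satisfies $\gamma^\circ(\lambda u)=\dil_\lambda\gamma^\circ(u)$. Taking top parts respects products and linear substitutions.

A \emph{system} is a finite list of terms $(\gamma_j,f_j)$ with $\gamma_j$ adapted and $f_j$ admissible. Each coordinate of $u$ either is \emph{frozen} at an integer of size $O(N)$ or runs over a progression of step $q$. The \emph{size} of the system is
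\[
\E_u\Big|\int\prod_jf_j(x\gamma_j(u))\Big| .
\]
Some of the unfrozen variables will be declared \emph{active}. Let $\cP_m$ be the set of adapted maps for which $\gamma_w$ has degree at most $w-m$ in the active variables, for every $w$; a negative degree means that $\gamma_w=0$. These degree conditions define ideals in the Lie algebra of polynomial maps satisfying the condition for $m=0$. Hence $\cP_m$ is a normal subgroup of the group $\cP_0$ of all adapted maps, and $\cP_{W+1}$ is trivial. For the same reason, if $h$ is a new inactive variable that translates the active ones, then
\begin{equation}\label{shift}
\beta(u+h)\in\beta(u)\cP_{m+1}\qquad\text{for }\beta\in\cP_m .
\end{equation}

\begin{lemma}\label{eliminate}
Split the terms of a system into nonempty lists $\mathcal K$ and $\mathcal F$. There are $t\ge1$ and adapted maps $\gamma_{j,\omega}(u,h_1,\dots,h_t)$, for $j\in\mathcal K$ and $\omega\in\{0,1\}^t$, depending only on the original maps and on the choice of $\mathcal K$ and of the active variables, with the following properties. If the original system has large size, then so does the system $(\gamma_{j,\omega},\cC^{|\omega|}f_j)$. Here each $h_k$ is a translation of the active variables, with coordinates running over the multiples of $q$ of size $O(N)$. Moreover:
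\begin{itemize}
\item[(i)] $\gamma_{j,0}=\gamma_j$ and $\gamma_{j,\omega}(u,0)=\gamma_j(u)$. Each $\gamma_{j,\omega}$ is a word in translates of the original maps in the active variables.
\item[(ii)] If $\omega\ne0$, there are $i\in\mathcal F$ and $k\le t$ such that setting $h_{k'}=0$ for all $k'\ne k$ turns $\gamma_{j,\omega}$ into $\gamma_i(u)\gamma_i(u+h_k)^{-1}\gamma_j(u+h_k)$.
\item[(iii)] If all the original maps lie in $\cP_m$, then $\gamma_{j,\omega}\in\gamma_j\cP_{m+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first describe one step. Choose some terms having a common map $\pi$, the \emph{pivot}. Replace the absolute value in the size by a unimodular weight depending on $u$, and substitute $y=x\pi(u)$. Apply Cauchy--Schwarz in $y$ and the inactive variables to remove the chosen functions. The active variables are duplicated as $u$ and $u+h$. Substituting $y=x\pi(u)$ again, we find that the square of the old size is $O(1)$ times the size of a new system. In it the chosen terms are absent, and every other term $(\gamma,f)$ has the two \emph{descendants} $(\gamma,f)$ and $(\gamma^*,\bar f)$, where
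\begin{equation}\label{star}
\gamma^*(u,h)=\pi(u)\pi(u+h)^{-1}\gamma(u+h).
\end{equation}
If $\gamma=\pi\beta$ with $\beta\in\cP_m$, then $\gamma^*=\pi(u)\beta(u+h)$. So \eqref{shift} gives
\begin{equation}\label{coset}
\gamma\in\pi\cP_m\quad\Longrightarrow\quad\gamma^*\in\gamma\cP_{m+1}.
\end{equation}

We claim that a list of terms whose maps lie in one coset of $\cP_m$ can be removed, with all its descendants, in finitely many steps whose pivots come from the list and its descendants. For $m=W+1$ one step suffices. For smaller $m$, divide the list into cosets of $\cP_{m+1}$ and remove the terms in one coset by downward induction. By \eqref{coset}, the descendants of the other terms of the list stay in their own cosets of $\cP_{m+1}$. The number of occupied cosets has therefore dropped, and we repeat. This proves the claim.

Apply the claim to $\mathcal F$ with $m=0$. Then (i) follows from \eqref{star}, and (iii) from \eqref{coset}. For (ii), choose $k$ with $\omega_k=1$. A step with $h=0$ leaves every map unchanged. So when the other $h_{k'}$ vanish, the $k$th pivot reduces to some $\gamma_i$ with $i\in\mathcal F$, and (ii) is \eqref{star}.
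\end{proof}

We call an adapted map $\gamma(p,u)$ \emph{generating in $u$} if the values $\gamma^\circ(0,u)$ at integer points span $\g/[\g,\g]$.

\begin{prop}\label{central}
Let $\gamma_j(p,u)$ be a nonempty finite list of adapted maps, each generating in $u$. Let $p$ be frozen, and let the coordinates of $u$ run over the multiples of $q$ of size $O(N)$. Suppose that $\phi,f_j$ are admissible and that
\[
\E_u\Big|\int\phi(x)\prod_jf_j(x\gamma_j(p,u))\Big|
\]
is large. Then $\E_{h\in(rZ)^t}\int\Delta_h\phi$ is large, where $r=q^W$ and $t\ge2$ depends only on the maps.
\end{prop}

\begin{proof}
A \emph{round} is an application of Lemma~\ref{eliminate} in which $\mathcal K$ consists of the single term $(1,\phi)$. This term survives each round, and below we speak only of the other terms. By (ii), each of their maps specializes to
\[
\partial_h\gamma(u):=\gamma(u)\gamma(u+h)^{-1}
\]
for some map $\gamma$ present before the round. Fix a basis $z_1,\dots,z_l$ of $Z$ and put $k_0=W2^W$.

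\smallskip
\emph{Step 1: lengthening the words.} Perform $L$ rounds, in each of which all unfrozen variables are active. Let $\gamma$ be a resulting map. By induction on $L$, an integer linear substitution turns $\gamma^\circ(0,\cdot)$ into
\[
g(v_1)g(v_2)^{-1}g(v_3)\cdots g(v_{2^L})^{-1},
\]
where $g=\gamma_j^\circ(0,\cdot)$ for some $j$ and the $v_i$ are independent variables. Since $g(0)$ is the identity, this specializes further to any word of length at most $2^{L-1}$ in values of $g$ and their inverses.

By (G2), there is an integer $\kappa\ge1$ such that each $\kappa z_i$ is a word in values $g(v)$ at integer points. Replacing every $v$ in this word by $\tau v$ gives $\kappa\tau^Wz_i$. We multiply $k_0$ such words for each $i$. Thus, if $L$ is big enough, every resulting $\gamma$ admits an integer matrix $A$ with
\begin{equation}\label{diagonal}
\gamma^\circ(0,A\tau)=\kappa\sum_{i\le l}\sum_{k\le k_0}\tau_{ik}^W\,z_i .
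\end{equation}

\smallskip
\emph{Step 2: lowering the degree.} Let $u$ now denote all the unfrozen variables. Perform $W-1$ rounds in which only $u$ is active. Let $\mathbf h_m$ collect the new variables of the $m$th round, and put $\mathbf h=(\mathbf h_1,\dots,\mathbf h_{W-1})$. By (iii), each resulting map lies in $\cP_{W-1}$. It therefore has the form
\[
\gamma=\gamma|_{u=0}+\ell ,
\]
where $\ell$ is linear in $u$ and takes values in $Z$ at integer points. By (i), $\ell$ vanishes whenever some $\mathbf h_m$ vanishes. Its total degree is at most $W$. Consequently $\ell=\ell(\mathbf h,u)$ is independent of $p$ and is $W$-linear in $(\mathbf h_1,\dots,\mathbf h_{W-1},u)$, with coefficients in $Z$.

We have $\partial_v\gamma=-\ell(\mathbf h,v)$. So by (ii), $-\ell$ specializes to $\partial_{h_W}\cdots\partial_{h_1}\gamma'$ for some map $\gamma'$ from Step~1. Take top parts, and substitute $p=0$, $u=0$, $h_m=A\tau^{(m)}$, with $A$ as in \eqref{diagonal} for $\gamma'$. All factors then lie in the abelian group $\g_W$. It follows that separate integer linear substitutions in the $W$ arguments of $\ell$ turn it into
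\begin{equation}\label{multilinear}
\pm\,\kappa\,W!\sum_{i\le l}\sum_{k\le k_0}\tau^{(1)}_{ik}\cdots\tau^{(W)}_{ik}\,z_i .
\end{equation}

\smallskip
\emph{Step 3: anti-concentration.} Let $\mathbf h$ and $v$ be uniformly random in boxes of multiples of $q$ of size $\asymp N$, centred at the origin. We claim that
\begin{equation}\label{anti}
\E_{\mathbf h}\max_z\ \Pr_v\big(\ell(\mathbf h,v)=z\big)\lesssim(q/N)^{Wl}.
\end{equation}
Divide all variables by $q$ and let $M\asymp N/q$. If $\Sigma$ is a subgroup of an integer lattice and $A$ is a fixed integer matrix, then for every $v_0$,
\[
\Pr_{|v|\le M}(v\in v_0+\Sigma)\lesssim\Pr_{|\tau|\le2M}(A\tau\in\Sigma).
\]
To see this, replace $v$ by $v+A\tau$, enlarge the range of $v$, and average over $|\tau|\le M$. For fixed $v$, the difference of any two permitted values of $\tau$ lies in $A^{-1}\Sigma$.

We apply this inequality to each of the $W$ arguments of $\ell$ in turn. It bounds the left side of \eqref{anti} by a constant times the probability that \eqref{multilinear} vanishes. By Birch's theorem \cite{Bi}, an integral form of degree $W\ge2$ in $\rho$ variables, whose singular locus has codimension greater than $(W-1)2^W$, has $O(M^{\rho-W})$ integer zeros of size $O(M)$. The singular locus of $\sum_{k\le k_0}\tau_k^{(1)}\cdots\tau_k^{(W)}$ has codimension $2k_0$. So this form vanishes with probability $O(M^{-W})$, which is also clear when $W=1$. The $l$ coordinates of \eqref{multilinear} are independent, and \eqref{anti} follows.

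\smallskip
\emph{Step 4: conclusion.} Let $\ell_1,\dots,\ell_{t'}$ be the linear maps from Step~2. For a large set of $\mathbf h$, the quantity
\[
\E_u\Big|\int\phi(x)\prod_{j\le t'}f'_j\big(x+\ell_j(\mathbf h,u)\big)\Big|
\]
is large, where the admissible functions $f_j'$ absorb the constants $\gamma|_{u=0}$. By \eqref{anti} and Markov's inequality, we may fix such an $\mathbf h$ for which every $\ell_j(\mathbf h,v)$ takes each value with probability at most $\delta^{-O(1)}(q/N)^{Wl}$.

Apply the step \eqref{star} with pivots $\ell_1,\dots,\ell_{t'}$ in turn. For a fixed value of the new variable, the two descendants of a term merge into one term with the same linear map. We find that
\[
\E_{v_1,\dots,v_{t'}}\Big|\int\Delta_{(\ell_1(\mathbf h,v_1),\dots,\ell_{t'}(\mathbf h,v_{t'}))}\phi\Big|
\]
is large. The differences are independent and lie in $q^WZ=rZ$. Hence $\E_{h\in(rZ)^{t'}}|\int\Delta_h\phi|$ is large.

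Finally, $B(O(N))$ meets $O(N^{D-Wl}r^l)$ cosets of $rZ$. Cauchy--Schwarz over these cosets gives $|\int g|^2\lesssim\E_{z\in rZ}\int\Delta_zg$ for every admissible $g$. This proves the proposition with $t=t'+1$.
\end{proof}

\begin{prop}\label{initial}
Let $W\ge d_2$. There is $t\lesssim1$ such that, if $f_0,f_1,f_2$ are admissible and $\Lambda_I(f_0,f_1,f_2)$ is large, then $\E_{h\in(rZ)^t}[\Delta_hf_1]_a$ is large for some modulus $r$.
\end{prop}

\begin{proof}
We may assume that $I$ has step $q$. Remove $f_0$ by Cauchy--Schwarz. This gives a system of large size in the variables $(n_1,n_2)\in I^2$, with maps
\[
a^{P(n_1)},\quad a^{P(n_2)},\quad b^{Q(n_1)},\quad b^{Q(n_2)}.
\]
Apply Lemma~\ref{eliminate} with both variables active, keeping the first two terms. The terms with $\omega=0$ combine to give
\[
\phi_{n_1,n_2}(x)=f_1(xa^{P(n_1)})\overline{f_1(xa^{P(n_2)})}.
\]
For $\omega\ne0$, use (ii) with $n_1=n_2=0$ and $h_k=(m,m)$. The top part becomes $b^{-c_Qm^{d_2}}a^{c_Pm^{d_1}}$. Since $d_1\ne d_2$, these elements span $\g/[\g,\g]$ as $m$ varies. So every map with $\omega\neq0$ is generating in the new variables.

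Proposition~\ref{central}, with $p=(n_1,n_2)$, now shows that $\E_{h\in(rZ)^t}\int\Delta_h\phi_{n_1,n_2}$ is large for a large set of $(n_1,n_2)$. This quantity is nonnegative for all $(n_1,n_2)$, as one sees by summing first over the last coordinate of $h$. Its average over $I^2$ is therefore large. Since $Z$ is central, that average equals
\[
\E_{h\in(rZ)^t}\int\big|\E_{n\in I}\Delta_hf_1(xa^{P(n)})\big|^2 .
\]
Lemma~\ref{weyl}(b) completes the proof.
\end{proof}

\section{Single scale estimates}\label{sec:single}

This section contains the proof of Theorem~\ref{inverse}. We shall deduce it from the following statement, which is proved by induction on $W$.

\begin{prop}\label{main}
Let $W\ge d_2$ and let $f_0,f_1,f_2$ be admissible functions on $\Gamma_W$. If $\Lambda_I(f_0,f_1,f_2)$ is large, then $[f_1]_a$ and $[f_2]_b$ are large.
\end{prop}

The induction starts from a one-dimensional lemma, proved by the degree lowering of \cite{PP1,Pe}. We include the argument because we need uniformity in $q$. In this lemma the group is $\Gamma_{d_1}=\Z$.

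\begin{lemma}\label{line}
Let $\psi$ be admissible on $\Z$, let $v$ be bounded, and let $\xi:\Z\to\R$. If
\[
\int\psi(x)\,\E_{n\in I}\,v(x+P(n))\,e(\xi(x)Q(n))
\]
is large, then $\xi(x)\in\M_{d_2}$ for some $x$ with $\psi(x)\ne0$.
\end{lemma}

\begin{proof}
Assume that $I$ has step $q$. Put
\[
F_n(y)=\psi(y-P(n))\,e\big(\xi(y-P(n))Q(n)\big),\qquad F=\E_{n\in I}F_n .
\]
The hypothesis says that $\int vF$ is large. So $\int|F|^2$ is large, and we may take $v=\bar F$. For each $x$, apply Cauchy--Schwarz $d_2+1$ times in $n$. This removes the phase $\xi(x)Q(n)$. Summing over $x$, we see that
\[
\E_{n\in I}\,\E_{h}\Big|\int\prod_{\omega\in\{0,1\}^{d_2+1}}\cC^{|\omega|}F\big(x+P(n+\omega\cdot h)-P(n)\big)\Big|
\]
is large, where the $h_i$ run over multiples of $q$ of size $O(N)$. The maps with $\omega\ne0$ are generating in $h$, so Proposition~\ref{central} applies for a suitable frozen $n$.

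For a residue class $\cR$ modulo a modulus $r$, write
\[
\int_\cR=rN^{-d_1}\sum_{y\in\cR},\qquad U_t(\cR)=\E_{h\in(r\Z)^t}\int_\cR\Delta_hF .
\]
By the preceding paragraph and the pigeonhole principle, $U_{t+2}(\cR)$ is large for some $\cR$ and some bounded $t\ge0$. We show that this implies the lemma if $t=0$, and that it implies the largeness of some $U_{t+1}(\cR'')$ if $t\ge1$. Iteration then finishes the proof.

For admissible $g$, Plancherel's theorem gives
\[
\E_{k\in(r\Z)^2}\int_\cR\Delta_kg\lesssim\sup_\beta\Big|\int_\cR g(y)e(\beta y)\Big|^2 .
\]
So there are a large set $H\subset(r\Z)^t$ and real numbers $\beta(h)$ such that
\begin{equation}\label{fourier}
\int_\cR\Delta_hF(y)\,e(\beta(h)y)\quad\text{is large for }h\in H .
\end{equation}
Put $\beta=0$ outside $H$. Apply Lemma~\ref{dual} with $\chi_h(y)=1_H(h)c_he(\beta(h)y)$, where the unimodular $c_h$ make the integrals positive. For a large set of $(h^0,h^1)$, all the $h^\omega$ lie in $H$ and
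\[
\E_{n\in I}\int_\cR\Delta_{h^1-h^0}F_n(y)\,e(\beta'y)\quad\text{is large},\qquad\beta'=\sum_\omega(-1)^{t+|\omega|}\beta(h^\omega).
\]
With $x=y-P(n)$, we have $\Delta_{h^1-h^0}F_n(y)=\Delta_{h^1-h^0}\psi(x)\,e(\xi'(x)Q(n))$ for a function $\xi'$ independent of $n$. Split $I$ into classes $I'$ modulo $r$. On each of them, $x$ runs over a single class modulo $r$. Hence $\E_{n\in I'}e(\beta'P(n)+\xi'(x)Q(n))$ is large for some $I'$ and some $x$ with $\psi(x)\neq0$. By Lemma~\ref{weyl}(a), $\beta'\in\M_{d_1}$ and $\xi'(x)\in\M_{d_2}$. If $t=0$, then $\xi'=\xi$ and we are done.

Let $t\ge1$. Fixing a suitable $h^1$, we obtain a large set of $h\in H$ on which
\[
\beta(h)=\beta_1(h)+\dots+\beta_t(h)+\rho(h)+\theta(h).
\]
Here $\beta_i$ is independent of $h_i$, $\rho(h)\in\Z/r'$ for a modulus $r'$ divisible by $r$, and $|\theta(h)|\le\delta^{-O(1)}N^{-d_1}$. After passing to a large subset, $\theta(h)$ is constant up to an error that is negligible in \eqref{fourier}. We absorb this constant into $\beta_1$. The function $e(\rho(h)y)$ is constant on classes modulo $r'$. So there are a class $\cR'$ modulo $r'$ and a class of $h$ modulo $r'$ for which
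\[
\E_h\Big|\int_{\cR'}\Delta_hF(y)\,e\Big(y\sum_i\beta_i(h)\Big)\Big|^2
=\E_{k\in r'\Z}\int_{\cR'}\E_h\,\Delta_h\Delta_kF(y)\prod_ie(-k\beta_i(h))
\]
is large; the sum over $h$ is normalized as for $(r'\Z)^t$.

We may regard these sums as taken in a cyclic group whose order is a multiple of $r'$ of size $O(N^{d_1})$, big enough to prevent wrap-around. For fixed $k$ and $y$, every factor except the conjugate or copy of $\Delta_kF(y+\Sigma h)$ omits some $h_i$. Apply \eqref{box}, and then H\"older's inequality in $k,y$. The result is that $U_{t+1}(\cR'')$ is large, where $\cR''$ is the class of $y+\Sigma h$ modulo $r'$.
\end{proof}

We next introduce central coordinates. Let $c\in\{a,b\}$ have weight less than $W$. Let $\iota_c:\Gamma\to\Z$ be the homomorphism that counts the exponent of $c$; it vanishes on $Z$. Put $\zeta_c(x)=(xc^{-\iota_c(x)})_W\in\g_W$. Then
\begin{equation}\label{zeta}
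\zeta_c(xc)=\zeta_c(x),\qquad\zeta_c(x+z)=\zeta_c(x)+z\quad(z\in Z),
\end{equation}
and $|\zeta_c|\lesssim N^W$ on $B(O(N))$. By (G1), the coefficients of the polynomial $m\mapsto\zeta_c(xa^m)$ have a bounded common denominator relative to $Z$, uniformly in $x\in\Gamma$. This denominator divides $q$, so
\begin{equation}\label{periodic}
\zeta_c(xa^m)-\zeta_c(x)\in rZ\qquad\text{whenever }qr\mid m .
\end{equation}
We write $\lfloor\cdot\rfloor:\g_W\to Z$ for rounding down in a fixed basis of $Z$.

\begin{lemma}\label{slicing}
Let $W\ge d_2$ and $l\ge1$. If $W>d_2$, assume Proposition~\ref{main} for $W-1$. Let $f_0,f_2$ be admissible, and let $v$ be bounded and invariant under $rZ$ for some modulus $r$. If $\Lambda_I(f_0,v,f_2)$ is large, then $[f_2]_b$ is large.
\end{lemma}

\begin{proof}
Passing to a subprogression, we may assume that $qr$ divides the step of $I$. Fix $n_0\in I$.

Suppose first that $W>d_2$. By \eqref{zeta}, each level set $\{\lfloor\zeta_b\rfloor=z\}$ is invariant under $b$ and meets every coset of $Z$ exactly once. It is therefore the image of a section $\sigma_z:\Gamma_{W-1}\to\Gamma_W$. By \eqref{zeta} and \eqref{periodic},
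\[
\sigma_z(xb)=\sigma_z(x)b,\qquad\sigma_z(xa^m)\in\sigma_z(x)a^m+rZ\quad\text{if }qr\mid m .
\]
Define $v_z(x)=v\big(\sigma_z(xa^{-P(n_0)})a^{P(n_0)}\big)$. For $n\in I$ we have $qr\mid P(n)-P(n_0)$, and so $v(\sigma_z(x)a^{P(n)})=v_z(xa^{P(n)})$. This gives the exact identity
\[
\Lambda_I(f_0,v,f_2)=N^{-Wl}\sum_{z\in Z}\Lambda_I(f_0\circ\sigma_z,\ v_z,\ f_2\circ\sigma_z),
\]
where the forms on the right are taken on $\Gamma_{W-1}$. Only $O(N^{Wl})$ values of $z$ contribute. By hypothesis, for a large set of $z$ there is a $b$-smooth $u_z$ such that $\int(f_2\circ\sigma_z)u_z$ is positive and large. Put $u(\sigma_z(x))=u_z(x)$ on these slices and $u=0$ on the others. Then $u$ is $b$-smooth and $\int f_2u$ is large.

Now let $W=d_2$. Then $\Gamma=\Z^2$, and $v(x_1,x_2)$ has period $r$ in $x_2$. For each residue $k$ modulo $r$, put
\begin{gather*}
g_k=f_0\,1_{x_2\equiv k},\qquad g_k'=f_2\,1_{x_2\equiv k+Q(n_0)},\\
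m_k(x_1,\xi)=\E_{n\in I}\,v(x_1+P(n),k)\,e(\xi Q(n)).
\end{gather*}
With $\hat g(x_1,\xi)=\sum_{x_2}g(x_1,x_2)e(-\xi x_2)$, we have
\[
\Lambda_I(f_0,v,f_2)=N^{-D}\sum_{k}\sum_{x_1}\int_0^1\hat g_k(x_1,-\xi)\,\hat g_k'(x_1,\xi)\,m_k(x_1,\xi)\,d\xi .
\]
Given any constant $C$, Lemma~\ref{line} provides parameters for $\M_{d_2}$, with modulus divisible by $r$, such that for every $k$,
\[
N^{-d_1}\sum_{|x_1|\lesssim N^{d_1}}\ \sup_{\xi\notin\M_{d_2}}|m_k(x_1,\xi)|\le\delta^C .
\]
Both $\int_0^1|\hat g_k|^2d\xi$ and $\int_0^1|\hat g_k'|^2d\xi$ are $O(N^{d_2}/r)$. So the frequencies outside $\M_{d_2}$ contribute $O(\delta^C)$, which is negligible for big $C$. By Cauchy--Schwarz, $\sum_k\nu_{g'_k}(\M_{d_2})$ is large, the spectral measures being taken for $b$. The operator $\mathsf A$ of \eqref{spectral} preserves residue classes modulo $r$. Therefore
\[
\sum_k\nu_{g_k'}(\M_{d_2})\le2\sum_k\int|\mathsf Ag_k'|^2=2\int|\mathsf Af_2|^2\lesssim[f_2]_b .\qedhere
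\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
We use induction on $W$. If $l=0$, then $W>d_2$ and $\Gamma_W=\Gamma_{W-1}$, so there is nothing to prove. Let $l\ge1$. Consider the following assertions about all $I$ and all admissible $f_0,f_1,f_2$ for which $\Lambda_I(f_0,f_1,f_2)$ is large:
\begin{align*}
\mathsf S_1(t):&\quad\E_{h\in(rZ)^t}[\Delta_hf_1]_a\ \text{ is large for some modulus }r;\\
\mathsf S_2(t):&\quad\E_{h\in(rZ)^t}[\Delta_hf_2]_b\ \text{ is large for some modulus }r.
\end{align*}
Proposition~\ref{initial} gives $\mathsf S_1(t)$ for some bounded $t$. We want $\mathsf S_1(0)$ and $\mathsf S_2(0)$, so it is enough to prove the following two implications.

\smallskip
\emph{$\mathsf S_1(t+1)$ implies $\mathsf S_2(t)$.} Put
\[
F_n(x)=f_0(xa^{-P(n)})f_2(xa^{-P(n)}b^{Q(n)}),\qquad F=\E_{n\in I}F_n .
\]
Since $\int f_1F$ is large, so is $\int|F|^2=\Lambda_I(f_0,\bar F,f_2)$. By $\mathsf S_1(t+1)$,
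\[
\E_{h\in(rZ)^t}\,\E_{z\in rZ}\,[\Delta_z\Delta_hF]_a
\]
is large. Fix $h$, write $g=\Delta_hF$, and choose $a$-smooth functions $u_z$ with $\int\Delta_zg\cdot u_z\ge\frac12[\Delta_zg]_a$.

The function $\zeta=r\lfloor\zeta_a/r\rfloor$ takes values in $rZ$. It is $a$-invariant and satisfies $\zeta(x+z)=\zeta(x)+z$ for $z\in rZ$. For each $x$, substitute $z=z'-\zeta(x)$ in the sum over $z$. Then
\[
\E_{z\in rZ}[\Delta_zg]_a\le2\,\E_{z'\in rZ}\int g(x)\,\overline{g(x+z'-\zeta(x))}\,u_{z'-\zeta(x)}(x).
\]
Only $|z'|\lesssim N^W$ contribute. For fixed $z'$, the second factor in the integral is $rZ$-invariant and the third is $a$-smooth. Choosing the best $z'$ for each $h$, we obtain $a$-smooth functions $u^{(h)}$ and bounded $rZ$-invariant functions $v^{(h)}$ such that $\E_h\int\Delta_hF\cdot u^{(h)}v^{(h)}$ is large.

Apply Lemma~\ref{dual}. Since $Z$ is central, $\Delta_kF_n$ is obtained from $F_n$ by replacing $f_0,f_2$ with $\Delta_kf_0,\Delta_kf_2$. So for a large set of $(h^0,h^1)$, with $k=h^1-h^0$, the form $\Lambda_I(\Delta_kf_0,uv,\Delta_kf_2)$ is large for some $a$-smooth $u$ and some bounded $rZ$-invariant $v$. Lemma~\ref{absorb} removes $u$, and Lemma~\ref{slicing} then shows that $[\Delta_kf_2]_b$ is large. The differences $k$ form a large subset of $(rZ)^t$, which proves $\mathsf S_2(t)$.

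\smallskip
\emph{$\mathsf S_2(t)$ implies $\mathsf S_1(t)$.} This time put
\[
F_n(x)=f_0(xb^{-Q(n)})f_1(xb^{-Q(n)}a^{P(n)}),\qquad F=\E_{n\in I}F_n .
\]
As before, $\Lambda_I(f_0,f_1,\bar F)$ is large. By $\mathsf S_2(t)$, there are $b$-smooth functions $u^{(h)}$ such that $\E_h\int\Delta_hF\cdot u^{(h)}$ is large. By Lemma~\ref{dual}, for a large set of $k\in(rZ)^t$ the form $\Lambda_I(\Delta_kf_0,\Delta_kf_1,u)$ is large with some $b$-smooth $u$. Remove $u$ by Lemma~\ref{absorb}, and remove the first function by Cauchy--Schwarz. Lemma~\ref{weyl}(b) shows that $[\Delta_kf_1]_a$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
We use Calder\'on's transference argument \cite{Ca}. By (G1), the group $\Gamma=\Gamma_{sd_2}$ acts on $\Omega$ on the right, with $ya=Ty$ and $yb=Sy$. Choose a unimodular $\phi$ with $\int\phi\,\mathfrak A_I(f,g)\,d\mu\ge\delta$. Let $\chi(x)=\chi_0(\dil_{1/N}x)$, where $\chi_0\in C_c^\infty(\g)$ takes values in $[0,1]$ and equals $1$ on a sufficiently big fixed ball. Then $\chi$ is admissible, $a$-smooth and $b$-smooth. For $y\in\Omega$ put
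\[
f_0^y(x)=1_{B(N)}(x)\phi(yx),\qquad f_1^y(x)=\chi(x)f(yx),\qquad f_2^y(x)=\chi(x)g(yx).
\]
Since $\mu$ is invariant, $\int_\Omega\Lambda_I(f_0^y,f_1^y,f_2^y)\,d\mu(y)\gtrsim\delta$. Hence Proposition~\ref{main} applies for all $y$ in a set of measure $\gtrsim\delta$. For each such $y$ there is an admissible $a$-smooth function $w=\chi u$ for which $\int f(yx)w(x)$ is large.

Take $C$ big compared with all the exponents obtained so far. For $1\le m\le M\le\delta^Cq^{-C}N^{d_1}$, we have $\int|w(xa^{-q^Cm})-w(x)|\le\delta^{C/2}$. So $f$ may be replaced in the last integral by $f^*=M^{-1}\sum_{m=1}^MT^{q^Cm}f$. Thus $\int1_{B(O(N))}(x)|f^*(yx)|$ is large for these $y$. Integration in $y$ gives $\|f^*\|_{L^1(\mu)}\ge\delta^{C}$. The argument for $g$ is the same.
\end{proof}

\section{Quantitative recurrence}\label{sec:rec}

Here we prove Theorems~\ref{recurrence} and \ref{density}. The conventions of Section~\ref{sec:prelim} are no longer in force, and all integrals are with respect to $\mu$. We use Pinsker's inequality: if $u,v\ge0$ both have integral $\alpha$, then $\int u\log(u/v)\ge\|u-v\|_1^2/(2\alpha)$.

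\begin{proof}[Proof of Theorem~\ref{recurrence}]
Let $C$ be a big integer as in Theorem~\ref{inverse}. Put
\[
f=1_A,\qquad\tau=\eta/100,\qquad\delta=\tau\alpha^3,\qquad J=2\lceil2\tau^{-2}\log(2/\alpha)\rceil .
\]
For $0\le j\le J$, define moduli and lengths by
\[
q_0=\lceil\delta^{-C}\rceil!,\quad q_{j+1}=q_j^C,\quad R=q_J,\quad M_J=R^3,\quad M_j=M_{j+1}^{4d_2}.
\]
Since $J\lesssim_\eta\log(2/\alpha)$, we have
\begin{equation}\label{length}
\log M_0=3(4d_2C)^J\log q_0\le(2/\alpha)^{O_\eta(1)} .
\end{equation}
Because $C$ is big, every error $O(R^{-1/2})$ below is smaller than $\delta^3$.

Let $E_jg=M_j^{-1}\sum_{m=1}^{M_j}T^{q_jm}g$ and $f_j=E_jf$. Define $f_j'$ in the same way with $S$ in place of $T$. If $q_j\mid k$, then $\|T^kf_j-f_j\|_\infty\le2|k|/M_j$. In particular,
\begin{equation}\label{nested}
\|E_jf_{j'}-f_j\|_\infty\le2/R\qquad(j<j').
\end{equation}

\smallskip
\emph{Choice of a scale.} Let $\mathcal H(g)=\int g\log g$. If $0\le g\le1$ and $\int g=\alpha$, then $\alpha\log\alpha\le\mathcal H(g)\le0$. By invariance of $\mu$ and Pinsker's inequality,
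\[
\mathcal H(g)-\mathcal H(E_jg)=\frac1{M_j}\sum_{m=1}^{M_j}\int T^{q_jm}g\,\log\frac{T^{q_jm}g}{E_jg}
\ge\frac1{2\alpha M_j}\sum_{m=1}^{M_j}\|T^{q_jm}g-E_jg\|_1^2 .
\]
Take $g=f_{j+2}$. The function $x\log x$ is H\"older continuous of order $1/2$ on $[0,1]$. So by \eqref{nested}, the left side equals $\mathcal H(f_{j+2})-\mathcal H(f_j)+O(R^{-1/2})$. Sum over even $j\le J-2$, for both $T$ and $S$. The telescoping sums total at most $2\alpha\log(1/\alpha)$. We can therefore fix an even $j\le J-2$ such that $g=f_{j+2}$ satisfies
\[
\frac1{M_j}\sum_{m=1}^{M_j}\|T^{q_jm}g-E_jg\|_1\le2\tau\alpha ,
\]
and the same holds for $S$ and $f'_{j+2}$. Comparing the terms with indices $m$ and $m+k/q_j$, we obtain
\begin{equation}\label{stable}
\|T^kg-g\|_1\le5\tau\alpha\qquad\text{whenever }q_j\mid k\text{ and }|k|\lesssim M_j/R .
\end{equation}

Let $N=M_{j+1}^3$, and let $n_0$ be a common root of $P,Q$ modulo $q_j$. Put
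\[
I=\{N/2<n\le N:\ n\equiv n_0\pmod{q_j}\}.
\]
Then $q_j\#I\ge N/3$. For $n\in I$, the numbers $P(n),Q(n)$ are nonzero multiples of $q_j$ of size $O(M_j/R)$.

\smallskip
\emph{The main term.} Fix $n\in I$, and put $\psi=T^{P(n)}f_{j+1}$ and $\psi'=S^{Q(n)}f'_{j+1}$. Average \eqref{stable} over $k=P(n)+q_{j+1}m$ with $1\le m\le M_{j+1}$. Together with \eqref{nested}, this gives $\|\psi-g\|_1\le6\tau\alpha$.

Let $\Theta(x)=\min(3,\alpha/x)$ for $x\ge0$; its Lipschitz constant is $9/\alpha$. Each shift occurring in $E_{j+2}$ changes $\psi$ by at most $2/R$ in the uniform norm. Since $g=E_{j+2}f$ and $x\Theta(x)\le\alpha$, it follows that
\[
\int f\,\Theta(\psi)=\int g\,\Theta(\psi)+O(1/R)\le\int\psi\,\Theta(\psi)+19\tau\alpha\le(1+19\tau)\alpha .
\]
The same bound holds for $\psi'$. We also have the pointwise inequality
\[
\psi\psi'\ge\alpha^2\big(3-\Theta(\psi)-\Theta(\psi')\big).
\]
Indeed, the right side is nonpositive if one of the values of $\Theta$ is $3$. Otherwise this is the inequality $xy+x^{-1}+y^{-1}\ge3$. Multiplying by $f$ and integrating, we get
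\begin{equation}\label{mainterm}
\int f\cdot T^{P(n)}f_{j+1}\cdot S^{Q(n)}f'_{j+1}\ge(1-38\tau)\alpha^3\qquad(n\in I).
\end{equation}

\smallskip
\emph{The error term.} Let $M=M_{j+1}^2$. Then $M\le\delta^Cq_j^{-C}N$, $|f-f_{j+1}|\le1$, and
\[
\Big\|\frac1M\sum_{m=1}^MT^{q_{j+1}m}(f-f_{j+1})\Big\|_\infty\le\frac{2M_{j+1}}M<\delta^C .
\]
The same is true for $S$ and $f-f'_{j+1}$. So Theorem~\ref{inverse}, with $q=q_j$, gives
\[
\|\mathfrak A_I(f-f_{j+1},f)\|_1<\delta,\qquad\|\mathfrak A_I(f_{j+1},f-f'_{j+1})\|_1<\delta .
\]
Combining this with \eqref{mainterm}, we conclude that
\[
\frac1{\#I}\sum_{n\in I}\mu\big(A\cap T^{-P(n)}A\cap S^{-Q(n)}A\big)\ge(1-38\tau)\alpha^3-6\delta\ge(1-\eta)\alpha^3 .
\]
Some $n\in I$ therefore has the required property, and $n\le N\le M_0$. The bound \eqref{length} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
We may assume that $E$ is nonempty and that $R$ is big. Let $\Xi$ be a random subset of the group which contains each point independently with probability $1/(2\#B_{3R})$. Call $g\in\Xi$ \emph{isolated} if $\Xi\cap gB_{3R}=\{g\}$. Let $E'$ be the union of the sets $gE$ over all isolated $g$; these sets are disjoint.

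On the probability space of $\Xi$, put $T\Xi=a^{-1}\Xi$, $S\Xi=b^{-1}\Xi$ and $A=\{1\in E'\}$. Then $(T,S)$ is a nilpotent pair of class $s$, and
\[
\alpha=\mu(A)\ge\frac{\#E}{4\,\#B_{3R}}\gtrsim\frac{\#E}{\#B_R}.
\]
The last inequality holds because $\#B_R$ is comparable to a power of $R$ \cite{Ba}. In this proof, implied constants may also depend on the group, its generators and $a,b$.

Apply Theorem~\ref{recurrence} with $\eta=1/2$. It gives $n\le\exp((2/\alpha)^C)$, with $P(n)Q(n)\ne0$, such that $1,a^{P(n)},b^{Q(n)}\in E'$ with positive probability. Suppose that $a^{P(n)}$ and $b^{Q(n)}$ lie in $B_R$. Then isolation forces the three points into a single set $gE$, and $E$ contains the configuration with $x=g^{-1}$. This is excluded, so $n\gtrsim R^{1/d_2}$. Hence $(2/\alpha)^C\gtrsim\log R$, which is the theorem with $c=1/C$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We finish with the examples behind Proposition~\ref{sharp}. They are standard, and the third is a construction of Frantzikinakis, Lesigne and Wierdl \cite{FLW}.

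\begin{proof}[Proof of Proposition~\ref{sharp}]
Suppose that $P,Q$ have no common root modulo $q$. Take $T=S$ to be the rotation by $1$ on $\Z/q\Z$, and $A=\{0\}$. Then every triple intersection is empty.

Next, let $T,S$ be the two shifts on $\{0,1\}^{\Z^2}$ with the Bernoulli measure of parameter $\alpha$, and let $A=\{y:y_{(0,0)}=1\}$. The triple intersection has measure exactly $\alpha^3$ whenever $P(n)Q(n)\ne0$.

For the third assertion, let $T$ be the shift on $\{0,1\}^\Z$ with the uniform measure, and let $A=\{y:y_0=1\}$. Choose a permutation $\pi$ of $\Z$ with $\pi(n^2)=n$ for all $n\ge0$. Define $(\Phi y)_0=y_0$ and $(\Phi y)_k=1-y_{\pi(k)}$ for $k\neq0$, and put $S=\Phi^{-1}T\Phi$. For every $n\ge1$, the sets $T^{-n}A=\{y_n=1\}$ and $S^{-n^2}A=\{y_n=0\}$ are disjoint.

Finally, take $P(n)=n^2$ and $Q(n)=n^2+n$. Let $T$ and $S$ be the rotations of $\R/\Z$ by $-\theta$ and $\theta$, where $\theta=1/(100N)$, and let $f(y)=g(y)=e(y)$. For $I=q\Z\cap[1,N]$ we have
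\[
|\mathfrak A_I(f,g)|=\frac qN\Big|\sum_{n\in I}e(\theta n)\Big|\ge\frac12 .
\]
On the other hand, for $M=\lfloor\delta^Cq^{-C}N^2\rfloor$ the average $M^{-1}\sum_{m=1}^MT^{q^Cm}f$ tends uniformly to zero as $N\to\infty$ with $\delta,q,C$ fixed.
\end{proof}

\end{document}
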